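\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\def\P{\mathbb{P}}
\newcommand\e{\varepsilon}
\newcommand\bw{\overline{w}}
\newcommand\bd{\bar\delta}
\newcommand\rmd{\mathrm{d}}
\newcommand\Ent{\mathrm{Ent}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A Gibbs phase rule for the spatial Lambda-Fleming-Viot process with selection and mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spatial $\Lambda$-Fleming-Viot process in $\R^d$, $d\geq 2$, with two types, mutation and monotone frequency-dependent selection. The reaction-diffusion equations that arise as scaling limits of such models can have several stable equilibria over an open set of parameters. We prove that any amount of genetic drift destroys this multistability. If one selection rule favours type $1$ strictly more than another, then the lowest equilibrium frequency of type $1$ under the first is at least the highest under the second. Along a strictly increasing family of rules, the process is therefore ergodic for all but countably many values of the parameter. The result holds for every impact and every strength of selection. It is an analogue of the Gibbs phase rule for a model with no known free energy, and Toom's automaton shows that monotonicity alone cannot give such a rule. Our proof uses Euclidean symmetry instead. Its main step combines a sharp threshold inequality with an entropy bound for the prediction of Lipschitz paths, to show that a sparse disagreement between two coupled populations is removed from a macroscopic region by a small change in selection.
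\end{abstract}

\tableofcontents

\section{Introduction}

Do the forces acting on a population determine its genetic composition, or does its history leave a permanent mark? The question is most pressing when selection favours whichever allele is common, as it does when heterozygotes are unfit. A deterministic model with weak mutation then has two stable equilibria over a whole interval of selection coefficients, and displays hysteresis. A finite population moves back and forth between these states. In a population spread over an infinite habitat the outcome is much less clear, because a local shift caused by genetic drift may either spread or be erased.

The spatial $\Lambda$-Fleming-Viot process (SLFV) of \cite{BEV} allows one to pose this question in a continuum of any dimension. Etheridge, V\'eber and Yu \cite{EVY} constructed the SLFV with selection and proved that, as the impact of reproduction events and the strength of selection tend to zero, it rescales to the Fisher-KPP equation. In dimension $d\geq2$ the noise vanishes in their limit. They proposed the SLFV itself as the substitute for a noisy reaction-diffusion equation in these dimensions, and anticipated similar limits under frequency-dependent selection. Such forms of selection are studied in \cite{EFP,EGL,FP}, again in regimes where the limit is deterministic. These results do not describe the equilibria of the process at fixed parameters.

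Here we show that, as far as equilibria are concerned, the noise can never be neglected. For $d\geq 2$, any impact and any monotone selection rule, multiple equilibria can occur for at most countably many values of a parameter that strictly favours one allele.

For ferromagnets in thermal equilibrium this is a classical form of the Gibbs phase rule. The pressure is convex in the external field, and the Gibbs state is unique wherever the pressure is differentiable \cite{LML}. No such argument is available without a Gibbsian description, and the conclusion can be false. Toom's North-East-Centre automaton is monotone and translation invariant, and it has two stationary distributions on an open set of parameters \cite{Toom,BG}. This phenomenon is not confined to discrete systems; see \cite{HJG,MST}. Toom's rule is anisotropic. For isotropic systems, a long-standing heuristic says that the direction in which a flat front moves selects the stable phase. It is due to Pomeau \cite{Pomeau} in physics, and it underlies the treatment of Wright's shifting balance in a continuous habitat \cite{RB}. A recent weak-noise theory based on it can be found in \cite{LBS}. Rigorous results in this spirit for particle systems rely on rapid stirring or weak selection, which permit comparison with a partial differential equation \cite{DN,CDP}. For monotone nearest-neighbour systems on $\Z$ with positive rates, ergodicity always holds \cite{Gray}. We know of no earlier result of the present kind, at arbitrary noise, for a class of non-Gibbsian bistable models in dimension two or more.

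\subsection{The spatial $\Lambda$-Fleming-Viot process with selection and mutation}

Let $w_t(y)\in[0,1]$ denote the frequency of type $1$ at $y\in\R^d$ at time $t$. (In \cite{EVY} this letter refers to type $0$.) Fix a radius $R>0$, an impact $u\in(0,1]$, a mutation rate $m>0$ and a mutational equilibrium $w_*\in[0,1]$. We write $\bw_t(x)$ for the average of $w_t$ over the ball $B(x,R)$. A \emph{selection rule} is a continuous nondecreasing function $g:[0,1]\to[0,1]$.

\begin{definition}\label{def:slfv}
The SLFV with selection rule $g$ evolves as follows. Between events, $\partial_tw_t(y)=m(w_*-w_t(y))$. Events $(t,x)$ form a Poisson point process of intensity $\rmd t\otimes\rmd x$. At each of them a parental type $e\in\{0,1\}$ is drawn, equal to $1$ with probability $g(\bw_{t-}(x))$, and
\begin{equation}\label{update}
w_t(y)=(1-u)w_{t-}(y)+ue\qquad\hbox{for }y\in B(x,R).
\end{equation}
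\end{definition}

Over a bounded time interval, each event is influenced by only finitely many others, so the process is well defined from any measurable initial condition. The neutral model is $g(w)=w$, and the fixed radius model of \cite{EVY} corresponds to $g(w)=w+sw(1-w)$. Values $g(0)>0$ and $g(1)<1$ allow the parent to be a mutant or an immigrant.

Drawing parental types from common uniform variables makes the process monotone in its initial condition and in $g$. Hence the limits
\[
\theta^-(g)=\lim_{t\to\infty}\E[w_t(y)\,|\,w_0\equiv0],\qquad
\theta^+(g)=\lim_{t\to\infty}\E[w_t(y)\,|\,w_0\equiv1]
\]
exist and do not depend on $y$. They are the mean frequencies in the lowest and highest stationary distributions. If they are equal, then any two coupled copies satisfy $\E|w_t(y)-w'_t(y)|\to0$. In that case there is a unique stationary distribution, it attracts every initial condition, and we call the process \emph{ergodic}.

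\subsection{Ordering and generic uniqueness of the equilibria}

Our main result is the following.

\begin{theorem}[Phase rule]\label{th:main}
Let $d\geq2$, $R>0$, $u\in(0,1]$, $m>0$ and $w_*\in[0,1]$. If two selection rules satisfy $g(w)<g'(w)$ for every $w\in[0,1]$, then
\[
\theta^+(g)\leq\theta^-(g').
\]
\end{theorem}

In other words, an arbitrarily small selective advantage outweighs the largest possible difference between initial conditions.

\begin{corollary}[No hysteresis]\label{cor:generic}
In the setting of Theorem~\ref{th:main}, let $(g_s)$ be selection rules indexed by a real interval, with $g_s<g_{s'}$ on $[0,1]$ whenever $s<s'$. Then the process is ergodic for all but countably many $s$. More precisely, it is ergodic at every interior point of continuity of $s\mapsto\theta^+(g_s)$.
\end{corollary}

\begin{proof}
Let $s'\uparrow s$ in $\theta^+(g_{s'})\leq\theta^-(g_s)\leq\theta^+(g_s)$. A monotone function has countably many discontinuities.
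\end{proof}

The classical diploid rule, with fitnesses $\phi_2,\phi_1,\phi_0>0$ for the genotypes $11$, $10$ and $00$, is
\begin{equation}\label{diploid}
g(w)=\frac{\phi_2w^2+\phi_1w(1-w)}{\phi_2w^2+2\phi_1w(1-w)+\phi_0(1-w)^2}.
\end{equation}
It fixes $0$ and $1$, but our result applies to it as soon as offspring can also mutate at birth. If they do so with probability $\nu$, then $e$ is replaced by $\nu+(1-2\nu)e$ in \eqref{update}.

\begin{corollary}[Diploid selection]\label{cor:diploid}
Let $d\geq2$ and $0<\nu<w_*<1-\nu$. For any $R,u,m,\phi_0,\phi_1$ as above, the SLFV with rule \eqref{diploid} and mutation at birth is ergodic for all but countably many $\phi_2$.
\end{corollary}

\begin{proof}
After a bounded time, $w_t$ takes its values in $[\nu,1-\nu]$. From then on $(w_t-\nu)/(1-2\nu)$ is a process as in Definition~\ref{def:slfv}, with rule $w\mapsto g(\nu+(1-2\nu)w)$. This rule increases with $w$, and it increases strictly with $\phi_2$ at every point of $[0,1]$.
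\end{proof}

\begin{remark}
Our proof needs both $m>0$ and strict inequality at the endpoints. In particular it does not cover $\nu=0$ in Corollary~\ref{cor:diploid}. We do not identify the exceptional parameters. One expects them to occur at first order transitions, for instance for symmetric selection against heterozygotes with small impact and weak mutation.
\end{remark}

\subsection{Structure of the paper}

Section~\ref{s:heur} explains the strategy. Section~\ref{s:aux} introduces an auxiliary process and its comparison properties. In Section~\ref{s:sparse} we show that sparse disagreements can be removed, and in Section~\ref{s:main} we deduce Theorem~\ref{th:main}. The sharp threshold estimate and the prediction lemma used in Section~\ref{s:sparse} are proved in Appendices~\ref{app:sharp} and~\ref{app:predict}.

\section{Heuristics}\label{s:heur}

Consider a wide strip, with type $1$ imposed on one side and type $0$ on the other. Some phase occupies the middle of the strip and holds its ground against type $0$. A small selective advantage can pay for a slow motion of the frame of reference, so with this advantage the middle phase advances. By isotropy it advances in every direction. A large droplet of it should therefore survive, and such droplets eventually appear by chance. Thus the lowest equilibrium under slightly stronger selection lies above the middle phase. Exchanging the types, the highest equilibrium under slightly weaker selection lies below it.

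The obstacle is that we know nothing about the middle phase. To patch pieces of it into a droplet, we need one coupled copy to dominate another \emph{everywhere} in a large block. Monotonicity and the pigeonhole principle only tell us that the copies disagree on a set of small density. This is a weak statement, since a rare disagreement might later grow to fill the block.

Two observations close the gap. First, each disagreement has a line of ancestors, which moves at bounded speed. A Lipschitz path is nearly straight at most scales, so a slowly moving observer can find it with a probability that is subpolynomially small. In the observer's frame the reproduction events still have their original law. This lets us pass from a ball of radius $k$ to a ball of radius $k^2$ at the price of a factor of about $\exp((\log k)^{0.9})$, where a union bound would cost $k^d$. Second, a sharp threshold inequality recovers this factor. Both steps consume some selective advantage, but the amounts are summable over the scales $k,k^2,k^4,\ldots$

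Several of these ideas have precedents. Spending small increments of a parameter is the sprinkling method of percolation theory; see for example \cite{GM}. The incompatibility of Lipschitz paths with sets of zero area appears in fractal percolation \cite{CPP}, and prediction at a well chosen time and scale appears in \cite{Drucker}. The use of translations to make influences small is in the spirit of \cite{BKS}. The sharp threshold inequality is Keller's extension \cite{Keller} of a theorem of Talagrand \cite{Talagrand}.

\section{An auxiliary process}\label{s:aux}

Fix $g<g'$. Choose $h>0$ and a nondecreasing function $G$, Lipschitz with constant $\Lambda\geq1$, such that
\begin{equation}\label{room}
g\leq G-h,\qquad G+h\leq g'.
\end{equation}
We measure time in units of a small $\e_0>0$, and let mutation act only at integer times, through $w\mapsto(1-q)w+qw_*$ with $q=1-\exp(-m\e_0)$. The intervals $(j-1,j]$, $j\in\Z$, are called \emph{slots}. A \emph{cell} is the product of a slot and a unit lattice cube.

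\subsection{Definition of the process}

Let $\omega$ be a Poisson point process of \emph{candidates}
\[
(t,x,e,\chi,\lambda)\in\R\times\R^d\times\{0,1\}\times[0,1]\times[0,2],
\]
whose intensity is $\e_0$ times the product of Lebesgue and counting measures. We call $e$ the type of the candidate. Link two occupied cells of the same slot if they are within distance $2R$, and let $W_Q$ be the number of candidates in the cluster of the cell $Q$. We take $\e_0$ so small that $\Lambda m\e_0\leq h/4$, that a cell is occupied with probability at most $1/2$, and that $W_Q$ has an exponential tail. The last property follows by comparison with a subcritical branching process. Constants $C$ may depend on the model, on $G$, $h$ and $\e_0$, and may change from line to line.

Fix $L>0$. A \emph{scheme} is specified by an integer starting time $t_0$, a constant initial value $0$ or $1$, a \emph{bias} $s(t)\in[-h/2,h/2]$ and a \emph{wall function} $\psi(t,x)$. Both functions are constant in $t$ on each slot, and $\psi$ is $1$-Lipschitz in $x$. The \emph{input} of a candidate with $t>t_0$ is
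\[
I=\begin{cases}1&\hbox{if }\psi(t,x)\geq L,\\ 0&\hbox{if }\psi(t,x)\leq-L,\\ \bw_{t-}(x)&\hbox{otherwise.}\end{cases}
\]
In the first two cases we say that the input is \emph{forced}. The candidate is \emph{executed}, meaning that \eqref{update} is applied, if
\begin{equation}\label{execute}
\begin{aligned}
&e=1,\quad\lambda\leq1+s(t),\quad\chi\leq G(I)+s(t),\qquad\hbox{or}\\
&e=0,\quad\lambda\leq1-s(t),\quad\chi\leq1-G(I)-s(t).
\end{aligned}
\end{equation}
Its \emph{outcome} is $1$ if it has type $1$ and is executed, or has type $0$ and is not executed. Otherwise the outcome is $0$. Frequencies are nondecreasing functions of earlier outcomes. Outcomes are nondecreasing functions of the input and the bias. It follows that outcomes increase when $s$ or $\psi$ increases, or when a scheme with initial value $1$ is started later.

Given the outcomes, $w_t(y)$ has the usual description in terms of a lineage. Retain each executed candidate with probability $u$ and mark each integer time with probability $q$, all independently. Go back from time $t$ until the first retained ball containing $y$, the first mark, or the time $t_0$. Record, respectively, the type of that ball, $w_*$, or the initial value. Then $w_t(y)$ is the mean of the recorded value. In particular, for an integer $S$, changing what happens before time $t-S$ changes $w_t$ by at most $(1-q)^S$, provided that the later outcomes are kept fixed.

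\subsection{Comparison properties}

A \emph{chain} is a sequence of candidates with decreasing times, in which consecutive centres are within distance $2R$. Its diameter is that of its set of centres.

\begin{lemma}[Finite speed]\label{lem:speed}
There is $K\geq1$ such that the following holds for every $r\geq1$. Given a time interval of length $r$ and a ball of radius $r$, the probability that some chain in this interval meets the ball and has diameter greater than $Kr$ is at most $C\exp(-r)$. Almost surely, no bounded time interval contains an infinite chain.
\end{lemma}

\begin{proof}
The expected number of chains of $N$ candidates in the interval that begin or end in the ball is at most $Cr^d(Cr)^N/N!$. Take $N=\lceil Kr/(4R)\rceil$ with $K$ large for the first claim, and let $N\to\infty$ for the second.
\end{proof}

This shows that schemes are well defined, and it justifies induction over the candidates.

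Let $\sigma$ and $\eta$ be two schemes driven by $\omega$. A \emph{defect} of $(\sigma,\eta)$ is a candidate whose outcome is $0$ in $\sigma$ and $1$ in $\eta$. The walls are \emph{ordered} at $(t,x)$ if $\eta$ is forced to $1$ there only when $\sigma$ is, and $\sigma$ is forced to $0$ there only when $\eta$ is.

\begin{lemma}[Ancestry of defects]\label{lem:ancestry}
Consider a defect at $(t,x)$. Suppose that both schemes started by time $t-S$, that the walls are ordered at $(t,x)$, and that $s_\sigma(t)-s_\eta(t)\geq\Lambda(1-q)^S$. Then there is a defect in $(t-S,t)\times B(x,2R)$.
\end{lemma}

\begin{proof}
Otherwise the inputs satisfy $I_\sigma\geq I_\eta-(1-q)^S$. Then $G(I_\sigma)+s_\sigma\geq G(I_\eta)+s_\eta$ and $s_\sigma\geq s_\eta$, so \eqref{execute} excludes a defect.
\end{proof}

For $X:\Z\to\R^d$, write $X_t=X_{\lceil t\rceil}$. Let $\omega^X$ be obtained from $\omega$ by moving each candidate from $(t,x)$ to $(t,x+X_t)$. If each $X_j$ is determined by the candidates up to time $j-1$ and by independent randomness, then $\omega^X$ has the same law as $\omega$. This is seen by conditioning on one slot at a time. All the paths $X$ that we use are of this kind.

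\begin{lemma}[Moving frames]\label{lem:frame}
There is $C_0\geq1$ with the following property. Let $X$ have steps of length at most $v$. Run a scheme $(s,\psi)$ on $\omega$ and a scheme $(s',\psi')$ on $\omega^X$, with the same starting time and initial value. Suppose that $\psi'(t,x+X_t)\geq\psi(t,x)$ and $s'\geq s$, and that $s'\geq s+C_0v$ from the first slot in which $X$ moves. Then each outcome in the second scheme is at least the corresponding outcome in the first, and
\[
\bw'_t(x+X_t)\geq\bw_t(x)-C_0v.
\]
The statement is pathwise, so it also holds with $\omega$ and $\omega^X$ exchanged and $X$ replaced by $-X$.
\end{lemma}

\begin{proof}
Fix a set of executed candidates. Let $w$ and $w^X$ be the frequencies that it produces before and after the displacement. It suffices to show that
\begin{equation}\label{shear}
|\bw^X_t(x+X_t)-\bw_t(x)|\leq Cv.
\end{equation}
Indeed, the left side is zero until $X$ moves, so the lemma then follows by induction over the candidates, with $C_0=\Lambda C\vee1$.

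We may assume that $X_t=0$. Condition on the retained balls and the marks in the lineage description. Let $B_1,\ldots,B_N$ be the retained balls since the last mark, most recent first, leaving out those too distant to meet $B(x,R)$ in what follows. Carry out the displacement in $N$ steps. The $i$th step translates all of $B_i,\ldots,B_N$ by the vector $a_i$ that brings $B_i$ to its final position. The sum $\sum_i|a_i|$ is at most $v$ times the number of slots since the last mark, so its mean is at most $v/q$.

The $i$th step changes the integral of the recorded value over $B(x,R)$ by at most the volume of $V\triangle(V+a_i)$, where $V=B(x,R)\setminus\bigcup_{i'<i}B_{i'}$. We claim that $V\triangle(V+a)$ has volume at most $C|a|$, however many balls have been removed. We may assume $|a|\leq R/2$. Let $Z$ be the set of their centres. Then $V\triangle(V+a)$ is contained in the union of $B(x,R)\triangle B(x+a,R)$ and
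\[
\{y\in B(x,2R):\ |\mathrm{dist}(y,Z)-R|\leq|a|\}.
\]
The Voronoi region of $z\in Z$ is star-shaped about $z$. The part of it at distance between $R-|a|$ and $R+|a|$ from $z$ therefore has at most $C|a|$ times the volume of the part within distance $R-|a|$. The latter parts are disjoint, and the relevant ones lie in $B(x,5R)$. This proves the claim and \eqref{shear}.
\end{proof}

\section{Removal of sparse defects}\label{s:sparse}

Fix $\bd\in(0,h/4]$ and an integer $S\geq 1$ with
\begin{equation}\label{defS}
\Lambda(1-q)^S\leq\bd/2.
\end{equation}
Let $\tau$ be a large integer and let $\gamma\in(0,1]$. Put $\mu(t)=1$ for $t>0$ and $\mu(t)=\gamma$ for $t\leq0$.

A \emph{pair} consists of two schemes $\sigma,\eta$ with a common bias $s$, where $|s|\leq h/4$, with wall functions $\psi_\sigma,\psi_\eta$, and with starting times at most $-S$. For $\delta\in[0,\bd]$, the pair at \emph{level} $\delta$ is obtained by using
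\begin{equation}\label{level}
(s+\delta\mu,\ \psi_\sigma+\delta\tau)\quad\hbox{for }\sigma,\qquad(s-\delta\mu,\ \psi_\eta-\delta\tau)\quad\hbox{for }\eta.
\end{equation}
The set of defects decreases as the level increases, and ordered walls remain ordered.

\begin{proposition}\label{prop:sparse}
There are $r_0,\e>0$ and $c_1\in(0,1)$, not depending on $\gamma$, with the following property. Suppose that, at level $0$, the walls are ordered in $(0,\tau]\times B(y,\tau)$ and the expected number of defects in $(0,\tau]\times B(y,r_0)$ is at most $\e\tau$. Then
\[
\P\big[\hbox{there is a level $\bd$ defect in }(\tau-S,\tau]\times B(y,c_1\tau)\big]\longrightarrow0
\]
as $\tau\to\infty$ with $\gamma$ fixed, uniformly in the pair, in $y$ and in $L$.
\end{proposition}

We take $y=0$. For an integer $t$, let $A(\delta,r,t)$ be the event that there is a level $\delta$ defect in $(t-S,t]\times B(0,r)$. The proof uses two lemmas, whose proofs are in the appendices.

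\begin{lemma}[Sharp threshold]\label{lem:sharp}
There is $k_*$, not depending on $\gamma$, such that the following holds for every pair once $\tau\geq\tau_0(\gamma)$. Let $k_*\leq k\leq\tau$, $n=\log k$, $t\in[\tau/2,\tau]$ and $0\leq\delta\leq\bd-n^{-0.01}$. Then
\[
\P[A(\delta,2k,t)]\leq\tfrac12\quad\Longrightarrow\quad\P[A(\delta+n^{-0.01},k,t)]\leq\exp(-n^{0.95}).
\]
\end{lemma}

\begin{lemma}[Prediction]\label{lem:predict}
For each $K'\geq1$ there is $C$ such that the following holds for all large $k$. Put $n=\log k$, $v=n^{-0.01}$ and $\ell=\lceil k^2\rceil$. Let $(\mathcal F_j)_{j\in\Z}$ be a filtration. Let $Y_0,\ldots,Y_\ell$ be random points of $B(0,K'\ell)$, not necessarily adapted, with $|Y_j-Y_{j-1}|\leq K'$. Then for at least $(1-v)\ell$ times $t\in\{1,\ldots,\ell\}$ there is a process $X$ such that:
\begin{itemize}
\item[$(i)$] $X_j$ is determined by $\mathcal F_{j-1}$ and independent randomness;
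\item[$(ii)$] $X_j=0$ for $j\leq t-C\ell/v$, and the steps of $X$ have length at most $v$;
\item[$(iii)$] for every $\mathcal F_t$-measurable random closed set $D$ with $\P[Y_t\in D]\geq1/3$,
\[
\P[\mathrm{dist}(X_t,D)\leq\sqrt d\,]\geq\exp(-4n^{0.9}).
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
\textbf{1) Scales.}
We may increase $k_*$. Put $r_0=k_*^2$, and choose $k_0\in[k_*,r_0]$ and $\bar\imath$ so that the sequence $k_{i+1}=k_i^2$ ends at $k_{\bar\imath}=\tau/\log\tau$. Let $n_i,v_i,\ell_i$ correspond to $k_i$ as in Lemma~\ref{lem:predict}, and set
\[
\delta_0=\bd/4,\qquad\delta_{i+1}=\delta_i+(C_0+1)v_i.
\]
Since $n_i=2^in_0$, for $k_*$ large we have $\delta_{\bar\imath}\leq\bd/2$ and $\prod_i(1-v_i)\geq1/2$. By \eqref{defS}, Lemma~\ref{lem:ancestry} applies in $(0,\tau]\times B(0,\tau)$ at every level $\delta\geq\delta_0$.

Call an integer $t\in[\tau/2+\sum_{i'<i}\ell_{i'},\,\tau]$ \emph{$i$-bad} if
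\[
\P[A(\delta_i,k_i,t)]>\exp(-n_i^{0.95}),
\]
and let $b_i$ be the number of such times. By hypothesis the probabilities $\P[A(\delta_0,k_0,t)]$, $\tau/2\leq t\leq\tau$, sum to at most $S\e\tau$. Hence $b_0\leq Sr_0\e\tau$.

\medskip\noindent\textbf{2) Passing to the next scale.}
We claim that
\begin{equation}\label{badcount}
(1-v_i)b_{i+1}\leq b_i.
\end{equation}
Drop the index $i$ from $k,n,v,\ell$, and put $\delta=\delta_i+C_0v$. Let $t^*$ be $(i+1)$-bad. By Lemma~\ref{lem:sharp}, $\P[A(\delta,2k^2,t^*)]>1/2$.

By Lemma~\ref{lem:speed} and a union bound, the following holds with probability at least $5/6$. Every chain in $[t^*-2\ell,t^*]$ that meets $B(0,2\ell)$ stays in $B(0,4K\ell)$, and it moves by at most $2K\lceil\sqrt k\rceil$ in any time interval of length $\lceil\sqrt k\rceil+S$. If $A(\delta,2k^2,t^*)$ also occurs, then Lemma~\ref{lem:ancestry} gives a chain of level $\delta$ defects, with time gaps less than $S$, that reaches back beyond time $t^*-3\ell/2$. Choose one measurably. Sample its position at intervals of length $\lceil\sqrt k\rceil$ and interpolate linearly. This gives a path $(Y_t)_{t^*-\ell\leq t\leq t^*}$ in $B(0,4K\ell)$, with steps at most $2K$, such that $Y_t$ is within $C\sqrt k$ of a defect with time in $(t-S,t]$. If either event fails, set $Y\equiv0$.

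Let $\mathcal F_t$ be generated by the candidates up to time $t$. Let $D_t$ be the closed $k/2$-neighbourhood of the centres of the level $\delta$ defects with times in $(t-S,t]$. This set is $\mathcal F_t$-measurable and $\P[Y_t\in D_t]\geq1/3$. So for at least $(1-v)\ell$ times $t\in(t^*-\ell,t^*]$, Lemma~\ref{lem:predict} provides a process $X$ that is within $\sqrt d$ of $D_t$ at time $t$ with probability at least $\exp(-4n^{0.9})$.

Since $\ell/v=o(\tau)$, the path $X$ vanishes up to time $0$, and $|X|\leq v\tau$ up to time $\tau$. Apply Lemma~\ref{lem:frame} to each of the two schemes. It shows that, up to time $\tau$, every level $\delta$ defect for $\omega$ is a level $\delta_i$ defect for $\omega^{-X}$. As $\omega^{-X}$ has the law of $\omega$, and $k/2+\sqrt d+S\leq k$, we obtain
\[
\P[A(\delta_i,k,t)]\geq\exp(-4n^{0.9})>\exp(-n^{0.95}).
\]
Thus at least $(1-v)\ell$ times in $(t^*-\ell,t^*]$ are $i$-bad. Counting the pairs $(t,t^*)$ proves \eqref{badcount}.

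\medskip\noindent\textbf{3) Conclusion.}
Set $c_1=\bd/(8C_0)$ and $\e=c_1/(8KSr_0)$. Then $b_{\bar\imath}\leq c_1\tau/(4K)$, so some integer $t\in[\tau-c_1\tau/(2K),\tau-S]$ is not $\bar\imath$-bad. For $x\in B(0,2c_1\tau)$, apply Lemma~\ref{lem:frame} with the path that moves linearly from $0$ to $x$ during $[0,t]$. Its speed is at most $4c_1$, so it costs at most $\bd/2$ in level. The probability of a level $\bd$ defect in $(t-S,t]\times B(x,k_{\bar\imath})$ is therefore at most $\exp(-n_{\bar\imath}^{0.95})$.

We can cover $B(0,2c_1\tau)$ by $C(\log\tau)^d$ such balls. Hence, with probability tending to one, there is no level $\bd$ defect in $(t-S,t]\times B(0,2c_1\tau)$. By Lemmas~\ref{lem:speed} and~\ref{lem:ancestry}, outside an event of vanishing probability, every defect in $(\tau-S,\tau]\times B(0,c_1\tau)$ has an ancestor in that set. The proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{th:main} (Phase rule)}\label{s:main}

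\subsection{Reduction to a strip}

The \emph{strip} is the scheme with $s=0$ and $\psi(t,x)=-x_1$. Let $a^+(L)$ and $a^-(L)$ be the monotone limits of $\E[\bw_0(0)]$ in the strip, as the starting time tends to $-\infty$, for the initial values $1$ and $0$. Then $a^-(L)\leq a^+(L)$.

Let $\zeta$ be the scheme with bias $h/4$, $\psi\equiv0$ and initial value $0$, and let $\underline a$ be the corresponding limit. This scheme has no forced inputs, so $\underline a$ does not depend on $L$.

\begin{proposition}\label{prop:droplet}
If $d\geq2$, then $\underline a\geq\limsup_{L\to\infty}a^+(L)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Over any time interval, the probabilities that a lineage escapes mutation under the continuous and the discrete mechanisms differ by at most $m\e_0$. For given outcomes, the two frequencies therefore differ by at most $m\e_0$. Consider the process with continuous mutation and bias $h/2$, started from $0$. Since $\Lambda m\e_0\leq h/4$, induction shows that its outcomes dominate those of $\zeta$. In the original time units, it executes events of types $1$ and $0$ at rates
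\[
(1+h/2)(G+h/2)\leq g',\qquad(1-h/2)(1-G-h/2)\geq1-g',
\]
where we used \eqref{room}. It is thus stochastically dominated by the SLFV with rule $g'$. By Proposition~\ref{prop:droplet},
\[
\theta^-(g')\geq\limsup_{L\to\infty}a^+(L)-m\e_0.
\]
Now exchange the two types and reflect $x_1$. This replaces $G$ by $1-G(1-\cdot)$ and $w_*$ by $1-w_*$, and it maps the strip to the strip of the new model. The same argument gives
\[
\theta^+(g)\leq\liminf_{L\to\infty}a^-(L)+m\e_0.
\]
Hence $\theta^+(g)\leq\theta^-(g')+2m\e_0$, and $\e_0$ can be taken arbitrarily small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:droplet}}

\noindent\textbf{1) Constants.}
Put $\alpha=h/16$, so that $\zeta$ has bias $4\alpha$. Fix $v_0\in(0,\alpha/C_0]$ and set $\bd=v_0/4$. Choose $S$ as in \eqref{defS}, and take $r_0,\e,c_1$ from Proposition~\ref{prop:sparse}. Let $C_1$ be the mean number of candidates per slot in a ball of radius $r_0$.

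We shall let $L\to\infty$, with $\tau=\lfloor L/C_2\rfloor$ for a constant $C_2$. Define
\[
\Delta=3Kd\tau,\quad\beta=12\Delta,\quad\mathcal B=3\beta\Z\cap[L/8,L/4],\quad\mathcal R=\tfrac12c_1\tau\Z\cap[0,2L].
\]
Take $C_2$ so large that $L\geq100\beta$ and $|\mathcal B|>4C_1/\e+3$. The cardinalities of $\mathcal B$ and $\mathcal R$ stay bounded as $L\to\infty$. We can therefore fix an integer $J>1+2C_1|\mathcal B||\mathcal R|/\e$, and we put $\gamma=1/J$. It matters here that $r_0$, $\e$ and $c_1$ do not depend on $\gamma$. Finally, let $\rho$ be a constant multiple of $\tau$ such that
\begin{equation}\label{flat}
\rho\geq10L+2J\tau,\qquad(3KJ\tau)^2/\rho\leq L/8.
\end{equation}

\medskip\noindent\textbf{2) Choice of a reference annulus.}
On $(-J\tau,\tau]$, define a bias by $s(t)=2\alpha+\bd$ for $t>0$ and
\[
s(t)=2\alpha+\gamma\bd\,(2\lceil t/\tau\rceil-1)\qquad\hbox{for }t\leq0.
\]
For $b\in\mathcal B$ and $1\leq j\leq J$, consider the scheme with this bias, started from $1$ at time $-j\tau$, with wall function
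\[
\Psi_b(t,x)=\rho+b+v_0(\lceil t\rceil-\tau)+\bd\tau-|x|.
\]
Its inputs are forced to $1$ inside a slowly expanding annulus and to $0$ outside it. Let $\tau N(b,j,r)$ be the expected number of outcomes equal to $1$ in $(0,\tau]\times B(y,r_0)$, where $|y|=\rho+r$. By rotation invariance, this does not depend on the direction of $y$.

The function $N$ takes values in $[0,C_1]$, is nondecreasing in $b$, and is nonincreasing in $j$. By the pigeonhole principle applied to $\sum_{b,r}N(b,j,r)$, there is $j_0\in\{2,\ldots,J\}$ such that
\begin{equation}\label{pigeon1}
N(b,j_0-1,r)-N(b,j_0,r)\leq\e/2\qquad\hbox{for all }b\in\mathcal B,\ r\in\mathcal R.
\end{equation}
A second application, to $N(\cdot,j_0,0)$, combined with \eqref{pigeon1}, gives $b$ with $b\pm3\beta\in\mathcal B$ and
\begin{equation}\label{pigeon2}
N(b+3\beta,j_0-1,0)-N(b-3\beta,j_0,0)\leq\e.
\end{equation}
Fix these $j_0$ and $b$.

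For $c\in\R^d$ and $i\in\Z$, let $\eta^{c,i}$ be the scheme started from $1$ at time $(i-j_0)\tau$, with wall function
\[
\psi^{c,i}(t,x)=\rho+b+v_0(\lceil t\rceil-i\tau)-|x-c|.
\]
Its bias is $2\alpha+2\gamma\bd(\lceil t/\tau\rceil-i)$ for $t\leq i\tau$, and $2\alpha+2\bd$ afterwards. These schemes are space-time translates of one another, and their biases lie in $[\alpha,3\alpha]$.

Let $y_*=\rho\mathbf e_1$, where $\mathbf e_1$ is the first basis vector. We claim that in $\eta^{0,0}$,
\begin{equation}\label{refdensity}
\E[\bw_0(y_*)]\geq a^+(L)-C_0v_0-o(1).
\end{equation}
Take $X_j=(\rho+v_0j)\mathbf e_1$. For $-J\tau<t\leq0$ and $|x|\leq3KJ\tau$, \eqref{flat} gives
\[
\psi^{0,0}(t,x+X_t)\geq b-x_1-|x|^2/\rho\geq-x_1.
\]
Replace $\psi^{0,0}(t,x)$ by its maximum with $-(x-X_t)_1$. This changes nothing in $B(y_*,2KJ\tau)$. By Lemma~\ref{lem:speed}, it changes $\bw_0(y_*)$ with probability $o(1)$. Since the bias is at least $\alpha\geq C_0v_0$, Lemma~\ref{lem:frame} compares the modified scheme with the strip, and \eqref{refdensity} follows.

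\medskip\noindent\textbf{3) Consecutive annuli are compatible.}
Let $\mathbb L=\frac12v_0\tau\Z^d$. A triple $(c,c',y)\in\mathbb L\times\mathbb L\times\R^d$ is \emph{admissible} if one of the following holds:
\begin{itemize}
\item[$(a)$] $|c-c'|\leq v_0\tau/2$ and $\rho\leq|y-c'|\leq\rho+2L$;
\item[$(b)$] $|c-c'|\leq\beta$ and $\big||y-c'|-\rho\big|\leq\beta/2$.
\end{itemize}
For $\pi\in\mathbb L$, put $U(\pi)=B(\pi,\rho+2L)$. Let $E(\pi,i)$ be the event that, for every admissible triple with $y\in U(\pi)$, no defect of $(\eta^{c,i-1},\eta^{c',i})$ has centre $y$ and time in $(i\tau-S,i\tau]$. We claim that
\begin{equation}\label{compatible}
\P[E(\pi,i)]\longrightarrow1.
\end{equation}

We may take $i=1$. Up to time $\tau$, the two schemes are the level $\bd$ version of a pair with the bias $s$ of Step 2. The starting times of this pair are $-j_0\tau$ and $-(j_0-1)\tau$, and its wall functions are
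\[
\psi_\sigma(t,x)=\Psi_b(t,x-c)+v_0\tau/2,\qquad\psi_\eta(t,x)=\Psi_b(t,x-c').
\]
The number of relevant $(c,c')$ is bounded as $L\to\infty$. For each of them we cover the admissible $y$ by a bounded number of balls $B(y',c_1\tau)$, and check the hypotheses of Proposition~\ref{prop:sparse} at $y'$.

In case $(a)$ we can choose $|y'-c'|-\rho\in\mathcal R$. Here $\psi_\sigma\geq\psi_\eta$, so the walls are ordered everywhere. Replacing $\psi_\sigma$ by $\psi_\eta$ can only add level $0$ defects. After this replacement the schemes differ only in their starting times, so the expected number of defects in $(0,\tau]\times B(y',r_0)$ is $\tau$ times a difference in \eqref{pigeon1}.

In case $(b)$ we can choose $\big||y'-c'|-\rho\big|\leq\beta$. Take $c''$ with $|y'-c''|=\rho$ and $|c''-c'|\leq\beta$. Both wall functions are within $3\beta$ of $\Psi_b(t,x-c'')$. In particular no input is forced in $(0,\tau]\times B(y',\tau)$. Moreover, both schemes lie between the translates by $c''$ of the two schemes in \eqref{pigeon2}. The expected number of level $0$ defects is again at most $\e\tau$. This proves \eqref{compatible}.

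\medskip\noindent\textbf{4) A path of good blocks.}
Call a candidate \emph{extra} if $e=1$, $1+3\alpha<\lambda\leq1+4\alpha$ and $\chi\leq\alpha$. Call it \emph{ordinary} otherwise. Extra candidates are always executed in $\zeta$ and never in any $\eta^{c,i}$. They are never defects of $(\zeta,\eta^{c,i})$, and they have no effect on $E(\pi,i)$.

Choose $N_0\geq 1$ with $\Lambda(1-u)^{N_0}\leq\alpha$. Say that $(\pi,i)$ is \emph{seeded} if the following holds for each ordinary candidate $(t,x)$ in $(i\tau-S,i\tau]\times U(\pi)$. Every point of $B(x,R)$ is covered by at least $N_0$ extra candidates that arrive before $t$, in the same slot, and after all earlier ordinary candidates within $2R$ of $x$. The input of such a candidate in $\zeta$ is at least $1-\alpha/\Lambda$. Consequently,
\begin{equation}\label{seed}
\hbox{if $(\pi,i)$ is seeded, no $(\zeta,\eta^{c,i})$ has a defect in }(i\tau-S,i\tau]\times U(\pi),
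\end{equation}
provided that $\zeta$ started before this time interval. Given the ordinary candidates, the probability of seeding is almost surely positive. Choose $p_L>0$ so that it is at least $p_L$ with probability at least $1-1/L$.

Call $(\pi,i)$ \emph{good} if the following three conditions hold.
\begin{itemize}
\item The event $E(\pi,i)$ occurs.
\item For $r=2\tau$ and $r=(J+1)\tau$, every chain of ordinary candidates in $[i\tau-r,i\tau]$ that meets $U(\pi)$ has diameter at most $Kr$.
\item The conditional probability of seeding is at least $p_L$.
\end{itemize}
By \eqref{compatible} and Lemma~\ref{lem:speed}, the probability of being good tends to one. Because of the second condition, goodness depends only on the ordinary candidates within a fixed multiple of $\tau$ of $(i\tau,\pi)$. The good sites thus form a finitely dependent field, whose range in lattice units is bounded as $L\to\infty$. By \cite{LSS}, such a field dominates an independent one whose density tends to one.

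By comparison with oriented percolation, with probability $1-o(1)$ there is a sequence $(\pi_i)_{i\leq0}$ in $\mathbb L$ such that $\pi_0=0$, $|\pi_{i-1}-\pi_i|\leq v_0\tau/2$, and every $(\pi_i,i)$ is good. Choose it as a function of the ordinary candidates. The seeding events along it are conditionally independent, each with probability at least $p_L$. Almost surely, then, some $(\pi_{i_0},i_0)$ is seeded.

\medskip\noindent\textbf{5) Following a defect back to the seed.}
Assume that the path exists and that $\zeta$ started before time $(i_0-1)\tau$. We show that $(\zeta,\eta^{0,0})$ has no defect in $(-S,0]\times B(y_*,2R)$.

For $y,\pi\in\R^d$, define a compact set $\mathcal C(y,\pi)$ of centres. It is $\{\pi\}$ if $|y-\pi|\geq\rho$. Otherwise,
\[
\mathcal C(y,\pi)=\big\{y-\rho\mathbf n:\ |\mathbf n|=1,\ \mathrm{angle}(\mathbf n,y-\pi)\leq7(1-|y-\pi|/\rho)\big\}.
\]
All unit vectors $\mathbf n$ are allowed when $|y-\pi|\leq\rho/2$, and the two formulas agree when $|y-\pi|=\rho$. Since $d\geq2$, any two unit vectors are joined by an arc of the sphere. The Hausdorff distance between two spherical caps is therefore at most the angle between their centres plus the difference of their angular radii. The direction of $y-\pi$ is locally $(2/\rho)$-Lipschitz where $|y-\pi|\geq\rho/2$. It follows that
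\begin{equation}\label{hausdorff}
\mathrm{dist}_H\big(\mathcal C(y,\pi),\mathcal C(y',\pi')\big)\leq10\,(|y-y'|+|\pi-\pi'|).
\end{equation}
This is our only use of the assumption $d\geq2$.

Suppose that there is a defect as above, with centre $y_0$. Put $y_1=y_*$ and $c_0=\tilde c_0=0$. For $i=0,-1,\ldots,i_0$ we construct points with these properties:
\begin{itemize}
\item $\tilde c_i\in\mathcal C(y_{i+1},\pi_i)$, and $c_i$ is a point of $\mathbb L$ nearest to $\tilde c_i$;
\item $y_i$ is the centre of a defect of $(\zeta,\eta^{c_i,i})$ with time in $(i\tau-S,i\tau]$;
\item $|y_i-y_{i+1}|\leq2K\tau$.
\end{itemize}
They hold for $i=0$. Given them for $i$, use \eqref{hausdorff} to choose $\tilde c_{i-1}\in\mathcal C(y_i,\pi_{i-1})$ within $10\Delta$ of $\tilde c_i$, and round it to $c_{i-1}\in\mathbb L$. We check that $(c_{i-1},c_i,y_i)$ is admissible and that $y_i\in U(\pi_i)$.

If $|y_i-\pi_i|\geq\rho+\Delta$, then $c_i=\pi_i$ and $c_{i-1}=\pi_{i-1}$. A defect cannot occur where the input of $\eta^{c_i,i}$ is forced to $0$, so $|y_i-c_i|\leq\rho+2L$. Thus $(a)$ holds and $y_i\in U(\pi_i)$.

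If $|y_i-\pi_i|<\rho+\Delta$, then $y_i\in U(\pi_i)$ and $\rho\leq|y_{i+1}-\tilde c_i|\leq\rho+2\Delta$. Hence $\big||y_i-c_i|-\rho\big|\leq4\Delta$, while $|c_{i-1}-c_i|\leq12\Delta$. Thus $(b)$ holds.

By $E(\pi_i,i)$, the defect at $y_i$ has outcome $1$ in $\eta^{c_{i-1},i-1}$. It is therefore a defect of $(\zeta,\eta^{c_{i-1},i-1})$. During $((i-1)\tau,i\tau]$, the biases of these two schemes differ by at least $\alpha$. Their walls are ordered in $B(y_i,2K\tau)$, because there
\[
\psi^{c_{i-1},i-1}\leq b+v_0\tau+3\beta<L.
\]
By Lemma~\ref{lem:ancestry} and the second condition of goodness, a chain of defects leads back to a time in $((i-1)\tau-S,(i-1)\tau]$ without leaving $B(y_i,2K\tau)$. We take $y_{i-1}$ to be the centre of its last member. This completes the induction.

At $i=i_0$ we obtain a defect in $U(\pi_{i_0})$, which contradicts \eqref{seed}.

\medskip\noindent\textbf{6) Conclusion.}
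When there is no defect in $(-S,0]\times B(y_*,2R)$, the value of $\bw_0(y_*)$ in $\zeta$ is at least its value in $\eta^{0,0}$ minus $(1-q)^S$, and $(1-q)^S\leq v_0$. Let the starting time of $\zeta$ tend to $-\infty$ and use \eqref{refdensity}. This gives
\[
\underline a\geq a^+(L)-(C_0+1)v_0-o(1).
\]
Letting $L\to\infty$ and then $v_0\to0$ proves Proposition~\ref{prop:droplet}.\hfill$\square$

\appendix

\section{Proof of Lemma~\ref{lem:sharp} (Sharp threshold)}\label{app:sharp}

Let $\Ent$ be the binary entropy function, in base $2$. Keller \cite{Keller} proves that, for a measurable $\{0,1\}$-valued function $f$ of finitely many independent uniform variables,
\begin{equation}\label{keller}
\mathrm{Var}(f)\leq C\sum_i\frac{H_i}{\log(4/(3H_i))},\qquad H_i=\E\big[\Ent(\E_if)\big].
\end{equation}
Here $C$ is universal and $\E_i$ averages over the $i$th variable only. No monotonicity is assumed. The inequality extends to countably many independent real variables when $\sum_iH_i<\infty$. To see this, condition on all but finitely many of them and pass to the limit, using the zero-one law and dominated convergence.

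Rename the level in the lemma $\delta_a$, and let $\delta$ range over the interval $\mathcal I=[\delta_a,\delta_a+n^{-0.01}]$. Let $r(\delta)$ decrease linearly from $2k$ to $k$ on $\mathcal I$. Put $A_\delta=A(\delta,r(\delta),t)$, let $f$ be its indicator, and let $p(\delta)=\P[A_\delta]$. The events $A_\delta$ decrease with $\delta$, so $p'$ exists almost everywhere.

For each cell $Q$ we use the following independent coordinates: the number $N_Q$ of candidates in $Q$, and, for every $j\geq1$, the time, the $d$ spatial coordinates and the marks $e,\chi,\lambda$ of a potential $j$th candidate. Only the first $N_Q$ of these candidates are present. A candidate is \emph{pivotal} if deleting it changes $f$. Let $P_Q$ be the number of pivotal candidates in $Q$, let $I_Q=\E[P_Q]$, and let $\mu_Q$ be the value of $\mu$ on $Q$. No constant below depends on $\gamma$.

\medskip\noindent\textbf{1) Pivotal candidates.}
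We show that, for almost every $\delta$,
\begin{equation}\label{russo}
\sum_Q\mu_QI_Q\leq2|p'(\delta)|.
\end{equation}
The condition on $\lambda$ in \eqref{execute} holds for both schemes, for neither, or for exactly one. In the last case that scheme is $\sigma$ if $e=1$, and $\eta$ if $e=0$. Let $z$ stand for all the coordinates of a candidate except $\lambda$. Write $f_z^{\rm both}$ and $f_z^{\rm one}$ for the value of $f$ after adding it with a mark $\lambda$ of the corresponding kind. A candidate of the second kind is not a defect, and monotonicity gives $f_z^{\rm one}\leq\min(f,f_z^{\rm both})$.

As $\delta$ increases, the interval of marks accepted by both schemes shrinks at rate $\mu$, and the interval accepted by one grows at rate $2\mu$. All the other effects of increasing $\delta$ decrease $f$. Apply the Margulis--Russo formula for Poisson processes \cite[Chapter 19]{LP} to this change in finitely many cells, and then exhaust the cells. With $\rmd z$ denoting the intensity, we get
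\[
|p'|\geq\int\mu\,\E\big[(f_z^{\rm both}-f_z^{\rm one})+(f-f_z^{\rm one})\big]\,\rmd z.
\]
The expression in square brackets bounds the change in $f$ caused by adding $z$ with any mark $\lambda\in[0,2]$. The Mecke formula now gives \eqref{russo}.

\medskip\noindent\textbf{2) Continuous coordinates.}
Call the spatial coordinates and the marks $\chi,\lambda$ \emph{smooth}. For such a coordinate $i$, let $\Gamma_i$ be the probability that $f$ is not constant as this coordinate varies. Put $\Gamma_Q=\sum_ij(i)^{-2}\Gamma_i$, where the sum is over the smooth coordinates of $Q$ and $j(i)$ is the number of the candidate concerned. We show that, for almost every $\delta$,
\begin{equation}\label{smooth}
\sum_Q\mu_Q\Gamma_Q\leq C|p'(\delta)|.
\end{equation}

Let $\Theta=\sup\{\delta\in\mathcal I:A_\delta\hbox{ occurs}\}$, with $\Theta=\delta_a$ if the set is empty. Change finitely many smooth coordinates, each by at most $\epsilon\mu_Qj(i)^{-2}$. For given outcomes, moving one ball by a distance $a$ changes the frequency in $L^1$ by at most $Ca$. Later events do not enlarge this difference, and each integer time multiplies it by $1-q$. Sum over $j$, over nearby cells and over earlier slots. Since $\mu$ is nondecreasing, an unforced input at time $t'$ changes by at most $C\epsilon\mu(t')$.

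By induction over the candidates, a change of level of size $C\epsilon$ compensates for this. It also compensates for the changes in the marks and in the positions relative to the walls and to $B(0,r(\delta))$. Hence $\Theta$ changes by at most $C\epsilon$. By Rademacher's theorem, almost surely
\[
\sum_i\mu_Qj(i)^{-2}|\partial_i\Theta|\leq C.
\]
If $f$ is not constant along coordinate $i$, then $\Theta$ takes the value $\delta$ along it. The one-dimensional area formula therefore gives
\[
\int_B\Gamma_i\,\rmd\delta\leq2\,\E\big[\mathbf 1_B(\Theta)\,|\partial_i\Theta|\big]
\]
for Borel sets $B$ in the interior of $\mathcal I$. Summing, $\int_B\sum_Q\mu_Q\Gamma_Q\,\rmd\delta\leq C\,\P[\Theta\in B]$. Lebesgue differentiation yields \eqref{smooth}.

\medskip\noindent\textbf{3) Entropy influences.}
We show that
\begin{equation}\label{entinf}
\sum_{i\in Q}H_i\leq C\,\E\big[P_Q\log(2+W_Q)\big]+C\Gamma_Q.
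\end{equation}
Let $i$ be a coordinate of the $j$th candidate of $Q$. Given the other coordinates, let $\varpi$ be the probability that this candidate is present and pivotal. Then $\Ent(\E_if)=\Ent(\varpi)\leq C\varpi\log(3/\varpi)$.

For the type $e$, we have $\Ent(\varpi)\leq2\varpi$. For a smooth coordinate, we use
\[
\Ent(\varpi)\leq C\varpi\log(2+j)+Cj^{-2}\mathbf 1_{\{0<\varpi<1\}},
\]
together with $j\leq W_Q$ for a candidate that is present.

Next consider the time coordinate. Within a slot, $f$ depends on times only through their order in each cluster. Let $l$ be the length of the interval containing our candidate when the slot is cut at the times of the other members of its cluster. If the candidate is pivotal, then $\varpi\geq l$. So $H_i\leq C\,\E[\mathbf 1_{\rm pivotal}\log(3/l)]$. Condition on the order of the times in the cluster and on all the remaining coordinates. This determines whether the candidate is pivotal, and $l$ is a sum of two spacings of $W_Q$ uniform points. The conditional mean of $1/l$ is thus $W_Q$. By Jensen's inequality, $H_i\leq C\,\E[\mathbf 1_{\rm pivotal}\log(3W_Q)]$.

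Finally consider $N_Q$. If $f$ depends on it, let $j$ be the first index at which the values for $N_Q=j$ and $N_Q=j-1$ differ. Then
\[
\Ent(\E_if)\leq\Ent(\P[N_Q\geq j])\leq Cj\log(2+j)\,\P[N_Q=j].
\]
The candidates of $Q$ are exchangeable, so $H_i\leq C\,\E[P_Q\log(2+N_Q)]$. Adding these bounds proves \eqref{entinf}.

Since $P_Q\leq W_Q$ and $W_Q$ has an exponential tail, splitting at $W_Q=C\log(1/I_Q)$ shows that, for small $I_Q$,
\[
\E\big[P_Q\log(2+W_Q)\big]\leq CI_Q\log\log(1/I_Q).
\]
Also $H_i\leq C\sqrt{I_Q}$ for every $i\in Q$. This follows from the last display for $N_Q$, and from $\Ent(\varpi)\leq C\sqrt\varpi$ for the other coordinates. Therefore, if $I_Q\leq M^{-1/5}$ with $M$ large,
\begin{equation}\label{cellbound}
\sum_{i\in Q}\frac{H_i}{\log(4/(3H_i))}\leq C\,\frac{\log\log M}{\log M}\,(I_Q+\Gamma_Q).
\end{equation}

\medskip\noindent\textbf{4) No cell has large influence.}
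Take $M=k$ for cells after time $0$, and $M=\tau$ for the others. For $a\in\{\mathbf e_1,2\mathbf e_1,\ldots,\lfloor\sqrt M\rfloor\mathbf e_1\}$, define $T_a\omega=\omega^X$ as follows. In the first case $X\equiv a$. In the second case $X=a$ up to time $0$, then $X$ moves linearly to $0$ at time $\lfloor\tau/4\rfloor$ and stays there. The map $T_a$ preserves the law of $\omega$ and moves the cell $Q$ under consideration onto $Q+a$. By Lemma~\ref{lem:frame}, \eqref{level} and the choice of $r(\delta)$,
\[
A_{\delta+C/\sqrt M}\subset T_a^{-1}A_\delta\subset A_{\delta-C/\sqrt M}.
\]
The function $p$ is monotone with values in $[0,1]$. By Markov's inequality, for a set of $\delta$ occupying at least half of $\mathcal I$, we have
\[
|p'(\delta)|\leq Cn,\qquad\P[f\neq f\circ T_a]\leq Cn/\sqrt M,
\]
for both values of $M$ and all $a$. For these $\delta$, the Mecke formula and the Cauchy--Schwarz inequality give
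\[
|I_Q-I_{Q+a}|\leq\E\big[(N_Q+\E N_Q)\mathbf 1_{\{f\neq f\circ T_a\}}\big]\leq C\sqrt n\,M^{-1/4}.
\]
Average over $a$ and use \eqref{russo}. For $k\geq k_*$ and $\tau\geq\tau_0(\gamma)$ we find
\[
I_Q\leq\frac{Cn}{\mu_Q\sqrt M}+C\sqrt n\,M^{-1/4}\leq M^{-1/5}.
\]

\medskip\noindent\textbf{5) Conclusion.}
Combine \eqref{keller}, \eqref{russo}, \eqref{smooth} and \eqref{cellbound}. On at least half of $\mathcal I$,
\[
p(1-p)\leq C|p'|\Big(\frac{\log n}n+\frac{\log\log\tau}{\gamma\log\tau}\Big)\leq n^{-0.98}|p'|,
\]
again for $k\geq k_*$ and $\tau\geq\tau_0(\gamma)$, because $n\leq\log\tau$. Unless $p$ reaches zero, the nonincreasing function $\log(p/(1-p))$ therefore drops by at least $n^{0.97}/2$ over $\mathcal I$. Its initial value is at most $0$, and the lemma follows.\hfill$\square$

\section{Proof of Lemma~\ref{lem:predict} (Prediction)}\label{app:predict}

Constants here depend only on $d$ and $K'$, and $H$ denotes Shannon entropy. Let $j_1$ be the least integer with $2^{j_1}\geq K'\ell$, so that $j_1\leq Cn$. Translate the dyadic partitions of $\R^d$ by an independent vector, uniform in $[0,2^{j_1})^d$, and add this vector to every $\mathcal F_j$. For $0\leq j\leq j_1$, let $Z_j=Z_j(t)$ be the index of the cube of side $2^j$ that contains $Y_t$. Put $T_j=2^j\lceil C'/v\rceil$ with $C'$ large, and $T_{-1}=0$.

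\medskip\noindent\textbf{1) The strategy.}
Fix $t$. For $j=j_1,\ldots,0$, draw a guess $\hat Z_j$ at time $t-T_j$ from the conditional law of $Z_j$ given $\mathcal F_{t-T_j}$ and $Z_{j+1}=\hat Z_{j+1}$. The last condition is omitted for $j=j_1$. If it has probability zero, choose any subcube of $\hat Z_{j+1}$. Let $X$ stay at $0$ until time $t-T_{j_1}$. During $[t-T_j,t-T_{j-1}]$ let it move linearly to the centre of $\hat Z_j$, and after time $t$ let it stay still. For large $C'$, properties $(i)$ and $(ii)$ hold.

Let $\mathbf P$ be the joint law of $\mathcal F_t$ and $(Z_j)$, and let $\mathbf Q$ be the joint law of $\mathcal F_t$ and $(\hat Z_j)$. By the chain rule, the relative entropy of $\mathbf P$ with respect to $\mathbf Q$ is
\[
\sum_j\big[H(Z_j|Z_{j+1},\mathcal F_{t-T_j})-H(Z_j|Z_{j+1},\mathcal F_t)\big].
\]
Since $Z_j$ determines $Z_{j+1}$, this is at most
\[
\mathcal H_t:=\sum_j\big[H(Z_j|\mathcal F_{t-T_j})-H(Z_j|\mathcal F_t)\big].
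\]
For any event $B$, the entropy inequality gives $\mathbf P[B]\log(1/\mathbf Q[B])\leq\mathcal H_t+\log2$. Apply it to the event that the smallest cube meets $D$. We see that $(iii)$ holds whenever $\mathcal H_t\leq n^{0.9}$. By Markov's inequality, it remains to prove that
\begin{equation}\label{avent}
\frac1\ell\sum_{t=1}^\ell\mathcal H_t\leq Cn^{7/8}.
\end{equation}

\medskip\noindent\textbf{2) A short description of the path.}
Extend $Y$ linearly between integers, and as a constant outside $[0,\ell]$. Let $M$ be a power of two in $[n^{1/4},2n^{1/4}]$. Let $V_j$ be the list of the values of $Y$ at multiples of $M2^j$, rounded to $(2^j/M)\Z^d$. The value at time $0$ has at most $(CM2^{j_1-j})^d$ possibilities, and each increment has at most $(CM^2)^d$. Thus
\[
H(V_j)\leq C(j_1-j)+C\Big(1+\frac\ell{M2^j}\Big)\log M.
\]

Let $Y^j$ be the linear interpolation of $V_j$, and put $\epsilon_j(t)=2^{-j}\E|Y_t-Y^j_t|$. Consider the difference between the indices of the cubes of side $2^j$ containing $Y_t$ and $Y^j_t$. Because the grid is uniformly translated, this $\Z^d$-valued variable has mean norm at most $C\epsilon_j(t)$. A $\Z^d$-valued variable of mean norm $a$ has entropy at most $C\sqrt a$. Hence $H(Z_j|V_j,\mathcal F_{t-T_j})\leq C\sqrt{\epsilon_j(t)}$, and the chain rule gives
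\[
H(Z_j|\mathcal F_{t-T_j})-H(Z_j|\mathcal F_t)\leq H(V_j|\mathcal F_{t-T_j})-H(V_j|\mathcal F_t)+C\sqrt{\epsilon_j(t)}.
\]
The variable $V_j$ does not depend on $t$. The differences of its entropies therefore telescope, and their sum over $t$ is at most $T_jH(V_j)$. Their contribution to \eqref{avent} is at most
\[
\sum_j\frac{T_jH(V_j)}\ell\leq\frac Cv\Big(1+\frac nM\Big)\log M\leq Cn^{7/8}.
\]

\medskip\noindent\textbf{3) Straightness at most scales.}
Let $\Pi_iY$ be the linear interpolation of $Y$ at multiples of $2^i$, so that $\Pi_0Y=Y$. The derivatives of the functions $\Pi_{i-1}Y-\Pi_iY$ are orthogonal in $L^2(\R)$. If $a_i$ are their norms, then $\sum_ia_i^2\leq C\ell$. The $i$th function vanishes on $2^i\Z$, so its own norm is at most $2^ia_i$. It follows that $2^{-i}\|Y-\Pi_iY\|_2\leq\sum_{i'\leq i}2^{i'-i}a_{i'}$. By Young's inequality,
\[
\sum_i4^{-i}\|Y-\Pi_iY\|_2^2\leq C\ell.
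\]
These functions are linear between integers, so the same bound holds with sums over integer times in place of integrals.

When $2^i=M2^j$, the path $Y^j$ is within $C2^j/M$ of $\Pi_iY$. The Cauchy--Schwarz inequality gives
\[
\frac1\ell\sum_{t=1}^\ell\sum_j\epsilon_j(t)\leq C\Big(\frac nM+M\sqrt n\Big)\leq Cn^{3/4}.
\]
A second application gives $\ell^{-1}\sum_{t,j}\sqrt{\epsilon_j(t)}\leq Cn^{7/8}$. This proves \eqref{avent} and the lemma.\hfill$\square$

\end{document}
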